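# Frequency-independent boundary element approximation for scattering by convex polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the scattering of a time-harmonic plane wave by an arbitrary sound-soft convex polyhedron in three dimensions. We construct explicit hybrid numerical-asymptotic spaces and prove that they approximate the Neumann trace at any prescribed algebraic rate in the number of degrees of freedom. The estimate is uniform in the wavenumber $k\ge1$ and in the incident direction, grazing directions included. For the associated Galerkin method, $O(\log^4k)$ degrees of freedom give an error smaller than any prescribed power of $1/k$. The proof uses an exact expansion in multiple edge diffractions and needs no knowledge of vertex diffraction coefficients.

*Keywords:* Helmholtz equation, high frequency, polyhedra, edge and vertex diffraction, $hp$-BEM, HNA method.

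## 1. Introduction

A boundary element method (BEM) based on piecewise polynomials has to resolve every wavelength on the surface of the scatterer. In three dimensions this takes of order $k^2$ degrees of freedom (DOFs), where $k$ is the wavenumber. Hybrid numerical-asymptotic (HNA) methods, surveyed by Chandler-Wilde et al. (2012), instead write the unknown as a sum $\sum_\psi V_\psi e^{ik\psi}$ with phases $\psi$ known in advance, and approximate only the amplitudes $V_\psi$. To justify such a method one must prove that the exact solution has this form, with amplitudes that do not oscillate.

In two dimensions this was done for convex polygons by Chandler-Wilde & Langdon (2007) and Hewett et al. (2013). It was extended to screens by Hewett et al. (2015), to certain non-convex polygons by Chandler-Wilde et al. (2015), and to a convex polygon with small neighbours by Gibbs et al. (2021). In each case the dimension of the HNA space needs to grow only like a power of $\log k$. Gibbs et al. point out that their approach depends on having an HNA space for the large obstacle.

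Much less is known in three dimensions. Ganesh & Hawkins (2011) give a hybrid method for smooth convex obstacles, and Hargreaves et al. (2015) report computations for screens. Phase-space discretisations need about $k^{5/2}$ volume unknowns; see Chaumont-Frelet et al. (2026) and the references there. Finding HNA representations with $k$-explicit amplitude bounds, in three dimensions as well as two, is the first open problem in the list of Chandler-Wilde et al. (2016). We know of no earlier polylogarithmic DOF bound for any polyhedron.

Polyhedra present three difficulties that convex polygons do not. A wave diffracted by an edge carries information about the incoming phase, so repeated diffraction keeps generating new phases. The transition regions of these waves overlap. Finally, the field diffracted by a vertex has no closed form.

In this paper we treat all convex polyhedra. For every $M$ we construct spaces $V_{n,p}$, with $n$ determined by $M$ and with dimension $O(p^4)$, such that the Neumann trace $\phi$ satisfies
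$$
\inf_{w\in V_{n,p}}\frac{\|\phi-w\|_{L^2(\Gamma)}}{\|\phi\|_{L^2(\Gamma)}}\le C\left(e^{-\tau p}+(k+p)^{-M}\right),\qquad k\ge1,\ p\ge1. \tag{1.1}
$$
Here $C$ and $\tau>0$ depend only on $M$ and the polyhedron. Thus a number of DOFs independent of the frequency suffices for any given accuracy. The phases and meshes do not depend on $k$, and are obtained by elementary ray tracing on the faces.

We start from the half-space representation used by Chandler-Wilde & Langdon (2007), and iterate it through overlapping wedges. This resembles the coupling of overlapping half-planes in Bonnet-Ben Dhia et al. (2022). Integrating along rays to obtain an edge integral goes back to Rubinowicz (1917). Iterated edge sources were used computationally by Asheim & Svensson (2013), and Hannay & Thain (2003) gave an exact multiple diffraction series in two dimensions. We also use the splitting of an oscillatory integral along complex paths, as in Huybrechs & Vandewalle (2006). What is new is an exact edge-to-edge recursion with uniform analytic bounds, and a proof that its high-order terms are either small or radiate from the vertices.

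### 1.1 Outline of the paper

The problem is stated in §2. In §3 we derive the exact expansion (Proposition 3.5) and convert it into a sum of explicit phases with analytic amplitudes (Theorem 3.9). In §4 we define the approximation space and prove the main result, Theorem 4.2. Galerkin and far-field error bounds follow in §5, and §6 discusses what remains open. The appendix proves an error bound for physical optics, which is used when $k$ is exponentially large in $p$.

## 2. Problem statement

Let $\Omega\subset\mathbb R^3$ be a bounded open convex polyhedron, scaled to have diameter one and containing the origin. Put $\Gamma:=\partial\Omega$ and $D:=\mathbb R^3\setminus\overline\Omega$, and let $\mathbf n$ be the unit normal pointing into $D$. Faces and edges are relatively open, and no two faces are coplanar. For $x$ in a face $F$ we write $h(x):=\operatorname{dist}(x,\partial F)$.

Given $k\ge1$ and a unit vector $d$, let $u^i(x):=e^{ikd\cdot x}$. The total field $u\in H^1_{\rm loc}(\overline D)$ satisfies
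$$
\Delta u+k^2u=0\ \text{ in }D,\qquad u=0\ \text{ on }\Gamma,
$$
and $u^s:=u-u^i$ satisfies the Sommerfeld radiation condition. With $\phi:=\partial u/\partial\mathbf n$ and $\Phi(R):=e^{ikR}/(4\pi R)$, Green's formula reads
$$
u^s(x)=-\int_\Gamma\Phi(|x-y|)\,\phi(y)\,ds(y),\qquad x\in D. \tag{2.1}
$$

Throughout, *constants* depend only on $\Omega$ and on the integers $M$ and $n$ introduced below. In particular they are independent of $k$ and $d$. We write $A\lesssim B$ if $A\le CB$ for such a constant.

Let $\mathcal S_k$ and $\mathcal D_k'$ be the single-layer and adjoint double-layer operators, and let $\hat\eta:=k|x|+i$. The star-combined equation is
$$
\mathcal A_k\phi=f_k:=(x\cdot\nabla-i\hat\eta)u^i,\qquad 
\mathcal A_k:=(x\cdot\mathbf n)(\tfrac12I+\mathcal D_k')+x\cdot\nabla_\Gamma\mathcal S_k-i\hat\eta\mathcal S_k .
$$
Spence et al. (2011) prove, for star-shaped Lipschitz obstacles, that on $L^2(\Gamma)$
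$$
|(\mathcal A_k\varphi,\varphi)|\ge\tfrac12\operatorname*{ess\,inf}_\Gamma(x\cdot\mathbf n)\,\|\varphi\|^2,\qquad\|\mathcal A_k\|\lesssim k. \tag{2.2}
$$
We need only crude a priori bounds on the solution.

**Lemma 2.1.** *The field $u^s$ is continuous on $\overline D$, and there is $q_0>2$, depending only on $\Omega$, such that*
$$
\|\phi\|_{L^2(\Gamma)}\lesssim k,\qquad\|\phi\|_{L^{q_0}(\Gamma)}\lesssim k^3,\qquad|u^s(y)|\lesssim k^3(1+|y|)^{-1}.
$$

*Proof.* The first bound follows from (2.2). Let $\chi$ be a fixed smooth cut-off equal to one near $\overline\Omega$. By (2.1), $\|\chi u\|_{L^2(D)}\lesssim k$, and $|u|+|\nabla u|\lesssim k^2$ on $\operatorname{supp}\nabla\chi$. Hence $\|\Delta(\chi u)\|_{L^2(D)}\lesssim k^3$.

On a bounded Lipschitz polyhedral domain, the inverse of the Dirichlet Laplacian is bounded from $L^2$ to $H^{s_0}$ for some $s_0>3/2$ (Dauge, 1988; Grisvard, 1992, §2.6). So $\|\chi u\|_{H^{s_0}(D)}\lesssim k^3$. The remaining claims follow from the trace and Sobolev embedding theorems, and from (2.1) away from $\Gamma$. ∎

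## 3. Representation and regularity of the solution on $\Gamma$

In §3.1 we introduce a way to keep track of analyticity. In §3.2 we expand $\phi$ in integrals over paths that go from edge to edge. In §3.3 we extract the phases from such integrals, and in §3.4 we estimate the remainder.

### 3.1 Sectorial functions

Let $\Sigma_\varepsilon:=\{w\in\mathbb C\setminus\{0\}:|\arg w|<\varepsilon\}$. For $w\in\Sigma_\varepsilon^m$, let $|w|$ be the vector of moduli and let $\langle w\rangle:=\max_i|\arg w_i|$.

**Definition 3.1.** A function $f:(0,\infty)^m\to(0,\infty)$ is *sectorial* if it extends holomorphically to $\Sigma_\varepsilon^m$ with
$$
|f(w)-f(|w|)|\le C\langle w\rangle f(|w|). \tag{3.1}
$$
For any positive function $f$, we write $A\prec f$ if $A$ extends holomorphically to $\Sigma_\varepsilon^m$ with $|A(w)|\le Cf(|w|)$. In both cases $C$ and $\varepsilon>0$ must be constants in the sense of §2.

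We shall reduce $\varepsilon$ finitely many times without comment.

**Lemma 3.2.**

1. *The coordinates and all positive constant functions are sectorial. So are sums, products, real powers and compositions of sectorial functions, and convergent integrals of uniformly sectorial families against positive measures.*
2. *If $A\prec f$, and $f$ and the components of $g$ are sectorial, then $A\circ g\prec f\circ g$.*
3. *Suppose that each of $l_1,l_2$ is identically zero or, up to sign, sectorial, and that they are not both zero. Then $r:=(l_1^2+l_2^2)^{1/2}$ is sectorial, and each of $r\pm l_1$ is sectorial or zero.*

*Proof.* Inequality (3.1) is preserved by sums and integrals. In the form $f(w)=f(|w|)(1+O(\langle w\rangle))$ it is preserved by products and powers.

Letting $\langle w\rangle\to0$ gives $|w_i\partial_if|\le Cf$ at positive points, so $\log f$ is Lipschitz in the variables $\log w_i$. If $g$ has sectorial components, then $\langle g(w)\rangle\lesssim\langle w\rangle$, and the Lipschitz bound gives $f(|g(w)|)=f(g(|w|))(1+O(\langle w\rangle))$. This proves the claim about compositions, and part 2.

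For part 3, note that $r+|l_1|$ is sectorial and $r-|l_1|=l_2^2/(r+|l_1|)$. ∎

Thus a formula without subtractions defines a sectorial function, with constants independent of its non-negative coefficients. This is why our estimates will be uniform in $d$.

We apply these notions to geometric variables through the following coordinates. An angle $\alpha\in(0,\pi)$ has coordinate $\tan(\alpha/2)$, so that $\sin\alpha$ is sectorial. A point of an open segment or open triangle with vertices $P_i$ has coordinates $\xi$ or $(\xi,\eta)$, where
$$
x=\frac{P_0+\xi P_1}{1+\xi}\qquad\text{or}\qquad x=\frac{P_0+\xi P_1+\xi\eta P_2}{1+\xi+\xi\eta}. \tag{3.2}
$$
An affine function which is positive on the segment or triangle is a non-negative combination of the barycentric coordinates. It is therefore sectorial, with absolute constants. Since $\xi$ and $\eta$ are ratios of barycentric coordinates, we may reorder the vertices or restrict to a subinterval without losing uniformity.

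We orient each edge and identify its points with arc length. On an edge $(a,b)$ put
$$
\delta(z):=\frac{(z-a)(b-z)}{b-a}=\xi\frac{dz}{d\xi}.
$$
The distance from $z$ to the nearer endpoint lies between $\delta(z)$ and $2\delta(z)$.

**Lemma 3.3.** *Let $E\ne E'$ be edges of one face, and let $z\in E$ and $z'\in E'$ have coordinates $w=(\xi,\xi')$. Let $r:=|z'-z|$, and let $\beta$ and $\alpha$ be the angles that $z'-z$ makes with $E$ and $E'$. Then $\delta(z)+\delta(z')\lesssim r$. The functions $r$, $\tan(\alpha/2)$ and $\tan(\beta/2)$ are sectorial, and $\cos\alpha$ and $\cos\beta$ change by $O(\langle w\rangle)$ between $|w|$ and $w$. Moreover,*
$$
\int_{E'}(\sin\beta\sin\alpha)^{-3/4}\,\frac{\sin\alpha}{r}\,dz'\lesssim1. \tag{3.3}
$$

*Proof.* The closed edges are either disjoint or meet at a fixed angle in $(0,\pi)$, which gives the first claim. Passing from $|w|$ to $w$ therefore changes the vector $z'-z$ by $O(\langle w\rangle r)$. This proves the claims about $r$ and the cosines.

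The function $r\sin\beta$ is affine and positive on $E'$, so $\sin\beta$ is sectorial. Now use
$$
\tan\frac\beta2=\frac{\sin\beta}{1+\cos\beta}=\frac{1-\cos\beta}{\sin\beta},
$$
choosing between the two forms according to the sign of $\cos\beta$ at $|w|$. The same argument applies to $\alpha$.

In (3.3) the measure is $d\beta$, and $\sin\alpha=|\sin(\beta-\beta_0)|$ with $\beta_0$ fixed. If the edges are not parallel, the singularities of the integrand are separate and integrable. If they are parallel, then $\sin\alpha=\sin\beta\gtrsim1$. ∎

### 3.2 The representation formula for the Neumann trace

Define
$$
K(R):=-\frac{2\Phi'(R)}R=\frac{e^{ikR}(1-ikR)}{2\pi R^3},\qquad
\mathcal I[m](z,\omega):=\int_0^\infty e^{ikt}m(t)\,u^s(z+t\omega)\,dt .
$$
The next lemma replaces a ray that leaves $\Gamma$ across an edge by rays that run over the two adjacent faces.

**Lemma 3.4 (Diffraction of a ray).** *Let $E$ be an edge of a face $G$ and let $z\in E$. Let $\omega$ be a unit vector parallel to $G$, pointing out of $G$ at an angle $\alpha\in(0,\pi)$ to $E$. For each of the two faces $H$ adjacent to $E$, let $\omega_H(\beta)$ be the unit vector pointing into $H$ at the angle $\beta$ to $E$.*

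*Suppose that $m$ is holomorphic in $\Sigma_\varepsilon$, with $|m|\le\Lambda$ and $m(t)=O(t^{-1/8})$ as $t\to+\infty$. Then*
$$
\mathcal I[m](z,\omega)=\sum_H\int_0^\pi\mathcal I\big[(\mathcal Mm)(\cdot,\alpha,\beta)\big](z,\omega_H(\beta))\,d\beta, \tag{3.4}
$$
*where*
$$
(\mathcal Mm)(\rho,\alpha,\beta)\prec\Lambda\,(\sin\alpha\sin\beta)^{-3/4}(1+k\rho)^{-1/8}. \tag{3.5}
$$
*The linear map $\mathcal M=\mathcal M_{G,E,H}$ is independent of $z$ and preserves holomorphic dependence on parameters.*

*Proof. Step 1: the Poisson kernel of the wedge.* Give $k$ a small positive imaginary part, and replace $u^s$ by the potential (2.1) with this wavenumber and the original density $\phi$. The new potential is in $H^1$ and decays exponentially. The kernel in (2.1) changes by at most $\min(\operatorname{Im}k,R^{-1})$. So the potential is continuous, is $O((1+|y|)^{-1})$ uniformly in $\operatorname{Im}k$, and tends to $u^s$ as $\operatorname{Im}k\to0$.

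Let $W\subset D$ be the union of the open half-spaces outside the two faces. It is a wedge of angle $\pi/\nu$, with $1/2<\nu<1$. Take cylindrical coordinates $(\varrho,\theta,z)$ about its edge, with $\theta=0$ on $H$, and for two points put
$$
R_c^2:=\varrho^2+\varrho'^2+2c\varrho\varrho'+(z-z')^2.
$$
The classical Dirichlet Green's function of $W$ (Macdonald, 1915; Bowman et al., 1969, Chapter 6) is $\mathcal G(\theta-\theta')-\mathcal G(\theta+\theta')$. Here $\mathcal G$ is even, $2\pi/\nu$-periodic and smooth away from the source. For $|\theta|<\pi$ it is given by
$$
\mathcal G(\theta)=\Phi(R_{-\cos\theta})-\frac1{2\pi}\sum_\pm\int_0^\infty(\partial_aP)(y,\pi\pm\theta)\,\Phi(R_{\cosh y})\,dy,
$$
where $P(y,a):=\log(\cosh\nu y-\cos\nu a)$.

The Poisson kernel on the half-plane $\theta'=0$ is $-2\mathcal G'(\theta)/\varrho'$. Since $P$ is harmonic, one integration by parts in $y$ shows that it equals
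$$
\varrho\int K(R_c)\,d\mu(c). \tag{3.6}
$$
The measure $\mu$ consists of a point mass $\sin\theta$ at $c=-\cos\theta$, together with the density
$$
\frac{d\mu}{dc}=\frac\nu\pi\,\frac{\sin\nu\pi\,\sin\nu\theta\,\sinh\nu y}{(\cosh\nu y-\cos\nu(\pi-\theta))(\cosh\nu y-\cos\nu(\pi+\theta))},\qquad c=\cosh y>1.
$$
By continuity, (3.6) also holds at $\theta=\pi$, where there is no point mass.

Our ray has $\theta=\pi$ if $H=G$, and $\theta=\pi/\nu-\pi\in(0,\pi)$ otherwise. In both cases $0<\nu(\pi+\theta)<2\pi$, so the density is $\lesssim\coth(\nu y/2)/\cosh\nu y\lesssim(c-1)^{-1/2}$. Consequently
$$
1+c\gtrsim1\ \text{ on }\operatorname{supp}\mu,\qquad\int\frac{d\mu(c)}{Z+1+c}\lesssim Z^{-1/2}\quad(Z>0). \tag{3.7}
$$

*Step 2: a change of variable.* For the points $z+t\omega$ and $z+\rho\,\omega_H(\beta)$ we have $\varrho=t\sin\alpha$, and $R=R_c$ is given by
$$
R^2=t^2+\rho^2+2t\rho(B-1),\qquad B:=1-\cos\alpha\cos\beta+c\sin\alpha\sin\beta .
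$$
Since $1-\cos\alpha\cos\beta\ge\frac12(\sin^2\alpha+\sin^2\beta)$, the first part of (3.7) gives
$$
B\gtrsim\sin^2\alpha+(1+c)\sin\alpha\sin\beta. \tag{3.8}
$$
Also $B=\sin\alpha\sin\beta\,\big(\frac12(Y+Y^{-1})+c\big)$, where $Y=\tan(\alpha/2)/\tan(\beta/2)$. The last factor is $\gtrsim Y+Y^{-1}$, so $B$ is sectorial in $(\alpha,\beta)$, uniformly in $c$.

The excess path length $s:=t+R-\rho$ increases from $0$ to $\infty$ with $t$. Direct calculation gives
$$
t=\frac{s(s+2\rho)}{2(s+\rho B)},\qquad R=\frac{s^2+2s\rho B+2\rho^2B}{2(s+\rho B)},\qquad\frac{dt}R=\frac{ds}{s+\rho B}. \tag{3.9}
$$
Thus $t$ and $R$ are sectorial in $(s,\rho,\alpha,\beta)$.

Insert the Poisson representation of $u^s$ into $\mathcal I[m]$, using the area element $\rho\,d\rho\,d\beta$ on each half-plane. Integrate first in $t$, change to the variable $s$, and rotate the $s$-contour through a small constant angle $\varepsilon_1$. This gives (3.4) with
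$$
(\mathcal Mm)(\rho,\alpha,\beta):=\frac{\rho\sin\alpha}{2\pi}\iint_0^{e^{i\varepsilon_1}\infty}e^{iks}\,m(t)\,\frac{t(1-ikR)}{R^2}\,\frac{ds}{s+\rho B}\,d\mu(c).
$$
These operations are justified at the end of the proof.

*Step 3: estimates.* Let $k$ be real. By sectoriality, $\mathcal Mm\prec\Lambda\sin\alpha\int(J_1+J_2)\,d\mu$, where, with $c_0:=\sin\varepsilon_1$ and all variables positive,
$$
J_1:=\int_0^\infty e^{-c_0ks}\frac{\rho t}{R^2}\frac{ds}{s+\rho B},\qquad
J_2:=k\int_0^\infty e^{-c_0ks}\frac{\rho t}{R}\frac{ds}{s+\rho B}.
$$
From (3.9) we have $\rho t/R\le s/B$ and $R(s+\rho B)\ge s\rho B$. These give
$$
J_1\lesssim\frac1{k\rho B^2},\qquad J_2\lesssim\frac1B\min\Big(1,\frac1{k\rho B}\Big).
$$
In addition, $J_1\le\int_0^\infty\rho tR^{-3}\,dt=1/B$. Using (3.8), we obtain
$$
J_1+J_2\lesssim\frac1{B(1+k\rho B)}\lesssim\frac{(\sin\alpha)^{-1/4}(1+k\rho)^{-1/8}}B .
$$
By (3.8), and (3.7) with $Z=\sin\alpha/\sin\beta$, we have $\sin\alpha\int B^{-1}d\mu\lesssim(\sin\alpha\sin\beta)^{-1/2}$. This proves (3.5).

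For fixed $\operatorname{Im}k>0$, the same estimates give absolute convergence on the real $s$-contour. This justifies Fubini's theorem and the rotation. On the rotated contour the estimates are uniform as $\operatorname{Im}k\to0$. Dominated convergence then gives (3.4) for real $k$. ∎

We now iterate the lemma. Fix a face $F$ and a point $z_0=x\in F$. An *itinerary* of length $j$ is a sequence $G_1=F,E_1,G_2,E_2,\dots,G_j,E_j$ in which $E_i$ is an edge of the face $G_i$, the face $G_{i+1}$ is adjacent to $E_i$, and $E_{i+1}\ne E_i$. We allow $G_{i+1}=G_i$.

For points $z_i\in E_i$ put
$$
r_i:=|z_i-z_{i-1}|,\qquad\omega_i:=\frac{z_i-z_{i-1}}{r_i},\qquad L_j:=r_1+\dots+r_j,\qquad L_0:=0.
$$
Let $\alpha_i$ and $\beta_i$ be the angles that $\omega_i$ and $\omega_{i+1}$ make with $E_i$. The angle subtended by $dz_i$ at $z_{i-1}$ is $d\omega_i:=r_i^{-1}\sin\alpha_i\,dz_i$. We write $\int_{(j)}$ for integration against $d\omega_1\cdots d\omega_j$, summed over all itineraries of length $j$.

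Define the weights
$$
m_0(\rho):=\frac{1-ik\rho}{2\pi\rho^2},\qquad m_j(\rho):=\big(\mathcal M[m_{j-1}(r_j+\cdot)]\big)(\rho,\alpha_j,\beta_j).
$$
In statements about analyticity, the *path variables* $(r_1,\alpha_1,z_1,\dots,z_j)$ are treated as independent, with $r_1$ a point of the segment $(0,3/2)$. By Lemma 3.3, the other lengths and angles of the path depend sectorially on them. Hence
$$
g_j:=kr_1^{-2}(\sin\alpha_1)^{-3/4}\prod_{i=2}^j(\sin\beta_{i-1}\sin\alpha_i)^{-3/4}(1+kr_i)^{-1/8}
$$
is sectorial. For $j\ge1$, induction using (3.5) gives
$$
m_j\prec g_j\,(\sin\beta_j)^{-3/4}(1+k\rho)^{-1/8} \tag{3.10}
$$
as a function of the path variables, $\beta_j$ and $\rho$. From (3.3) and $r_1\ge h(x)$ we have
$$
\int_{E_j}g_j\,d\omega_j\lesssim g_{j-1}\quad(j\ge2),\qquad\int_{E_1}g_1\,d\omega_1\lesssim kh(x)^{-2}. \tag{3.11}
$$
These two bounds remain true if the factors $(1+kr_i)^{-1/8}$ are deleted from every $g_j$.

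**Proposition 3.5.** *For every $n\ge2$ and $x\in F$,*
$$
\phi(x)=b_Fu^i(x)-\sum_{j=0}^{n-1}Q_j(x)+\int_{(n)}e^{ikL_n}A_n. \tag{3.12}
$$
*Here $b_F$ is independent of $x$, $|b_F|\lesssim k$, and*
$$
Q_j:=\int_{(j+1)}e^{ik(L_j+d\cdot z_j)}\int_{\rho_j}^{r_{j+1}}e^{ik\rho(1+d\cdot\omega_{j+1})}m_j(\rho)\,d\rho,
$$
*with $\rho_0:=1/k$ and $\rho_j:=0$ for $j\ge1$. Moreover $A_n\prec k^3g_n$ as a function of $(r_1,\alpha_1,z_1,\dots,z_{n-1})$, uniformly for $z_n\in E_n$.*

*Proof.* Let $\Pi$ be the plane of $F$. The half-space representation is
$$
u^s(x+t\mathbf n)=\int_\Pi tK(|x+t\mathbf n-y|)\,u^s(y)\,dy,\qquad t>0.
$$
It holds for complex $k$ by the method of images, and for real $k$ by the limit used in Lemma 3.4. Differentiate at $t=0$ and use polar coordinates about $x$, noting that $\rho K(\rho)=e^{ik\rho}m_0(\rho)$.

On $F$ we have $u^s=-u^i$. Write the integral over $F$ as the integral of the same plane wave over the disc $|y-x|<1/k$, plus oriented radial integrals from $1/k$ to $r_1$. The disc gives $u^i(x)$ times a double-layer potential with smooth density, which depends only on $kt$ and $d$. Its derivative at $t=0$ is therefore $O(k)$. Adding $\partial u^i/\partial\mathbf n$, we obtain $\phi=b_Fu^i-Q_0+\mathcal R_1$, where
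$$
\mathcal R_j:=\int_{(j)}e^{ikL_j}A_j,\qquad A_j:=\mathcal I[m_{j-1}(r_j+\cdot)](z_j,\omega_j).
$$
By Lemma 3.4,
$$
A_j=\sum_H\int_0^\pi\!\int_0^\infty e^{ik\rho}m_j(\rho)\,u^s\big(z_j+\rho\,\omega_H(\beta_j)\big)\,d\rho\,d\beta_j. \tag{3.13}
$$
For all but finitely many $\beta_j$, the ray in (3.13) crosses $H=G_{j+1}$ and leaves it at a point $z_{j+1}$ of another edge. Splitting the integral at $\rho=r_{j+1}$, and using $u^s=-u^i$ on $H$, gives $\mathcal R_j=-Q_j+\mathcal R_{j+1}$. This proves (3.12).

In (3.13) with $j=n$, the factor $u^s$ involves no path variable except $z_n$. The bound on $A_n$ therefore follows from (3.10) and Lemma 2.1. ∎

### 3.3 The phases generated by an edge

A *phase* is a function $y\mapsto c+e\cdot y$ with $|e|=1$, or a function $y\mapsto c+|y-v|$ with centre $v$. Here $c$ is real; it can be absorbed into amplitudes, and we omit it when convenient. An *edge wave* is a pair $(I,\psi)$, where $I=(a,b)$ is a subinterval of an edge $E$ and $\psi$ is a phase whose centre, if it has one, is not in $I$.

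Let $G$ be a face adjacent to $E$. Take Cartesian coordinates in its plane with $E\subset\{x_2=0\}$ and $G\subset\{x_2>0\}$. On $I$ the phase has one of the following two forms, and we define its continuation $\psi_*$ into $G$ accordingly:
$$
\begin{aligned}
\text{(P)}\quad&\psi(z)=z\cos\vartheta,\quad0\le\vartheta\le\pi,&\psi_*(x)&:=x_1\cos\vartheta+x_2\sin\vartheta;\\
\text{(C)}\quad&\psi(z)=\sqrt{(z-v_1)^2+v_2^2},\quad v_2>0,\qquad&\psi_*(x)&:=|x-(v_1,-v_2)|.
\end{aligned}
$$
This is the law of edge diffraction of Keller (1962).

**Definition 3.6 (Phases and lines).** The edge wave $(I,\psi)$ *generates* on $G$ the three phases
$$
\psi_*,\qquad\psi_a(x):=\psi(a)+|x-a|,\qquad\psi_b(x):=\psi(b)+|x-b|.
$$
It also generates at most five lines. Through each of $a$ and $b$ we take the lines parallel and perpendicular to $\nabla\psi_*$ at that point, and in case (C) we add the line $x_1=v_1$. Those lines that cross another edge of $G$ divide it into intervals. Each such interval (the whole edge, if no line crosses it), paired with any of the three phases, is a *child* of $(I,\psi)$.

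Let $\mathcal W_1$ consist of the pairs $(E,d\cdot y)$ and $(E,|y-v|)$, for all edges $E$ and vertices $v$. Let $\mathcal W_{j+1}$ consist of the members of $\mathcal W_j$ and all their children. For a face $F$, let $\mathcal L_n(F)$ be the set of lines generated on $F$ by $\mathcal W_n$. Let $\mathcal P_n(F)$ be the set of phases so generated, together with $d\cdot x$.

Children are edge waves, because the centres of their phases lie in $\{x_2\le0\}$. All these sets are independent of $k$, and have at most $C^n$ members with $C$ depending only on $\Omega$.

**Lemma 3.7 (Edge integrals).** *Let $X\subset\overline G\cap\{x_2>0\}$ be an open segment or open triangle. Suppose that each line generated by $(I,\psi)$ either misses $X$ or contains it. For $x\in X$ and $z\in I$, let $r:=|x-z|$, let $\alpha$ be the angle between $z-x$ and $E$, and let*
$$
s:=r+\psi(z)-\psi_*(x)\ge0 .
$$
*Suppose that $A\prec f$, with $f$ sectorial, in the independent variables $(w,x,z,r,\alpha,s)$. Here $r\in(0,3/2)$ and $w$ denotes any further variables. Give $r$, $\alpha$ and $s$ the values above, and assume that $f^\sharp(w,x):=\int_If\,dz$ is finite. Then $f^\sharp$ is sectorial, and*
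$$
\int_Ie^{ik(r+\psi(z))}A\,dz=\sum_{\bullet\in\{a,b,*\}}e^{ik\psi_\bullet(x)}A_\bullet(w,x),\qquad A_\bullet\prec f^\sharp .
$$
*The constants are independent of $I$, $\psi$ and $X$.*

*Proof.* We shall use $s$ as the variable of integration. Extend $\psi$ to all real $z$ by (P) or (C). Then $s$ is strictly convex in $z$ and vanishes at a single point $z_*$. The exceptions are the cases $\vartheta=0$ and $\vartheta=\pi$ of (P), where $s$ is monotone and we put $z_*=-\infty$ and $z_*=+\infty$ respectively.

The sign of $z_*-a$ is determined by the position of $x$ relative to the line through $a$ parallel to $\nabla\psi_*(a)$. So it is the same for all $x\in X$, and likewise for $z_*-b$. We split $I$ at $z_*$ if $z_*\in I$. By the reflection $x_1\mapsto-x_1$, it suffices to treat an interval $(a',b)$ on which $s$ increases, where $a'=a$ or $a'=z_*$. Let $s_0<s_1$ be the values of $s$ at its ends.

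*Step 1: $s_0$ and $s_1$ are sectorial in $x$, or zero.* At $z_*$ we have $s=0$. Put $l:=|x-a|-\nabla\psi_*(a)\cdot(x-a)$. By Lemma 3.2(3) and the choice of lines, $l$ is sectorial or zero. In case (P), $s(a)=l$. In case (C), the same lemma shows that $\psi_a$ and $\psi_*$ are sectorial, and
$$
s(a)=\psi_a-\psi_*=\frac{2\psi(a)\,l}{\psi_a+\psi_*}.
$$
The same argument applies at $b$.

*Step 2: on the branch $z>z_*$, the functions $\tan(\alpha/2)$ and $\partial_zs$ are sectorial in $(x,s)$.* Let $\theta$ be the polar angle of $x-z$, so that $\alpha\in\{\theta,\pi-\theta\}$. Let $\vartheta$ be the polar angle of $\nabla\psi_*(z)$. Put $T:=\tan(\theta/2)$ and $U:=\tan(\vartheta/2)$. Then
$$
x_2T^{\pm1}=r\pm(z-x_1),\qquad\partial_zs=\cos\vartheta-\cos\theta=\frac{2(T-U)(T+U)}{(1+T^2)(1+U^2)} .
$$
On our branch $T>U$. It suffices to show that $T$ and $T-U$ are sectorial, and that $U$ is sectorial or zero.

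In case (P), $U\ge0$ is a fixed number, and $(T-U)^2/T=Z:=s/(x_2\cos^2(\vartheta/2))$. Hence
$$
2\sqrt T=\sqrt Z+\sqrt{Z+4U},\qquad T-U=\sqrt{ZT}.
$$
In case (C) we have $v_2U^{\pm1}=\psi(z)\pm(v_1-z)$, and therefore
$$
x_2T^{\pm1}+v_2U^{\pm1}=s+\psi_*\pm(v_1-x_1).
$$
Multiply these two equations and put $Y:=T/U$. This gives $(Y-1)^2/Y=Z:=s(s+2\psi_*)/(x_2v_2)$. Hence
$$
2\sqrt Y=\sqrt Z+\sqrt{Z+4},\quad U=\frac{s+(\psi_*+v_1-x_1)}{x_2Y+v_2},\quad T=YU,\quad T-U=U\sqrt{ZY}.
$$
The function $\psi_*+v_1-x_1$ is sectorial by Lemma 3.2(3). The formulae contain no other subtraction, so the claim follows in both cases.

*Step 3: parametrisation.* Writing $z(s)$ for the inverse function on this branch, we have
$$
z(s'')-z(s')=(s''-s')\int_0^1\frac{dy}{(\partial_zs)\big(x,(1-y)s'+ys''\big)} . \tag{3.14}
$$
By Step 2, the integral is sectorial whenever $s'$ and $s''$ are. This also holds when $s'=0$ and $z_*$ is finite.

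It follows that $s_1-s_0$ is sectorial. Indeed, either $s_0=0$, or $a'=a$ and $s_1-s_0$ is $b-a$ divided by such an integral. Now put
$$
s=\frac{s_0+ts_1}{1+t},\qquad0<t<\infty,
$$
so that
$$
s-s_0=(s_1-s_0)\frac t{1+t},\qquad s-s_1=-\frac{s_1-s_0}{1+t}. \tag{3.15}
$$
By (3.14), $z-a'$ and $b-z$ are sectorial in $(x,t)$. If $a'=z_*>a$, then $z_*-a$ is sectorial by (3.14) on the other branch. So $z-a$ is sectorial in every case.

The derivative $\partial_tz=(s_1-s_0)(1+t)^{-2}/\partial_zs$ is sectorial. So is $r=x_2/\sin\alpha$, and so is $3/2-r$ because $r\le1$. Thus the coordinates of all the arguments of $A$ are sectorial in $(w,x,t)$. By Lemma 3.2,
$$
\tilde A:=A\,\partial_tz\prec\tilde f:=f\,\partial_tz,
$$
and both $\tilde f$ and $\int_0^\infty\tilde f\,dt$ are sectorial. The last integral is the contribution of $(a',b)$ to $f^\sharp$.

*Step 4: splitting the integral.* The integral over $(a',b)$ is $e^{ik\psi_*}\int_0^\infty e^{iks}\tilde A\,dt$. For real $(w,x)$, rotate the contour to $\arg t=\varepsilon_1$, a small constant. This is allowed because $\operatorname{Im}s\ge0$ in the sector swept out, and because $t\tilde f\to0$ along sequences tending to $0$ and to $\infty$.

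Split the new contour at $|t|=1$. For $|t|\le1$, the argument of $t/(1+t)$ lies in $[\varepsilon_1/2,\varepsilon_1]$. For $|t|\ge1$, the argument of $-1/(1+t)$ lies in $[\pi-\varepsilon_1,\pi-\varepsilon_1/2]$. So, by (3.15), $|e^{ik(s-s_0)}|\le1$ on the first part and $|e^{ik(s-s_1)}|\le1$ on the second. These bounds persist for complex $x$ as long as $|\arg(s_1-s_0)|<\varepsilon_1/2$.

The two parts are therefore $e^{ik(\psi_*+s_0)}$ and $e^{ik(\psi_*+s_1)}$ times amplitudes that are $\prec f^\sharp$. Finally, $\psi_*+s_0$ is $\psi_a$ or $\psi_*$, and $\psi_*+s_1=\psi_b$. ∎

**Corollary 3.8.** *Fix an itinerary of length $j\le n$, and let $(E_j,\psi_0)\in\mathcal W_1$. Let $s$ be the variable of Lemma 3.7 for this edge wave, with $(x,z)$ there replaced by $(z_{j-1},z_j)$. Suppose that $A\prec\Lambda g_j$ as a function of the path variables and $s$. Then, on each open triangle in $F$ that misses the lines $\mathcal L_n(F)$,*
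$$
\int e^{ik(L_j+\psi_0(z_j))}A\,d\omega_1\cdots d\omega_j=\sum_{\psi\in\mathcal P_n(F)}V_\psi e^{ik\psi},\qquad V_\psi\prec\Lambda kh^{-2}.
$$

*Proof.* Include the sectorial factors $r_i^{-1}\sin\alpha_i$ in the amplitude and in its majorant. If $j\ge2$, apply Lemma 3.7 to the $z_j$-integral, taking for $X$ each of the intervals into which $E_{j-1}$ is divided. The result is a bounded number of integrals with one variable fewer, each ending in a child of $(E_j,\psi_0)$.

Repeat this, taking the given triangle for $X$ in the final application. Each step integrates the majorant over part of an edge, so the final bound follows from (3.11). ∎

### 3.4 Analyticity and bounds for the amplitudes

Let $\gamma_0$ be the smallest interior angle of any face, and put $\ell:=\lceil2\pi/\gamma_0\rceil$.

**Theorem 3.9.** *Let $M\in\mathbb N$ and $n=1+8M\ell$. There is a constant $c_1>0$ with the following property. For every $N\in\mathbb N$, every face $F$, and every open triangle $X\subset F$ that misses the lines $\mathcal L_n(F)$,*
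$$
\phi=\sum_{\psi\in\mathcal P_n(F)}V_\psi e^{ik\psi}+\mathcal E\qquad\text{on }X,
$$
*where*
$$
V_\psi\prec2^Nk^4h^{-2},\qquad|\mathcal E|\lesssim k^4h^{-2}\left(e^{-c_1N}+(k+N)^{-M}\right).
$$
*The constants are independent of $k$, $d$, $N$ and $X$.*

*Proof.* We treat the terms of (3.12) in turn. The term $b_Fu^i$ already has the required form.

*Step 1: the terms $Q_j$.* Write $r=r_{j+1}$ and $q:=1+d\cdot\omega_{j+1}\ge0$. Put $\lambda:=2e^{i\varepsilon_1}$, with $\varepsilon_1$ a small constant. Split the $\rho$-integral along straight segments as $\int_{\rho_j}^\lambda-\int_r^\lambda$.

On the first segment $|e^{ik\rho q}|\le1$, and the integral depends on $z_{j+1}$ only through the direction $\omega_{j+1}$. Integrate over all these directions, which form a set independent of $z_j$. For $j=0$ the result is $u^i(x)$ times a number of size $O(k^2)$. For $j\ge1$ it is $\int_{(j)}e^{ik(L_j+d\cdot z_j)}A$, with $A\prec g_j$ by (3.10). Corollary 3.8 applies to this integral.

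The second segment gives $\int_{(j+1)}e^{ik(L_{j+1}+d\cdot z_{j+1})}A$, where
$$
A:=(\lambda-r)\int_0^1e^{ikt(\lambda-r)q}\,m_j\big(r+t(\lambda-r)\big)\,dt .
$$
Use the coordinates of §3.3 for $E_{j+1}$ and $G_{j+1}$. Then $\cos\vartheta=d_1$ and $\sin\vartheta\ge|d_2|$, and
$$
q=s/r+(\sin\vartheta-d_2)\sin\alpha_{j+1}.
$$
So $q$ is sectorial in the path variables and $s$, uniformly in $d$. In a sufficiently narrow sector we have $\arg(\lambda-r)\in[\varepsilon_1/2,\pi/2]$ and $|\arg q|<\varepsilon_1/2$, so the exponential has modulus at most one. The segment from $r$ to $\lambda$ lies in $\Sigma_{2\varepsilon_1}$, and its points have modulus $\gtrsim|r|$. Hence $A\prec g_{j+1}$, and Corollary 3.8 applies again.

*Step 2: paths that pass close to a vertex.* We use the entire cut-off function
$$
\chi(t):=\frac1{(N-1)!}\int_0^te^{-y}y^{N-1}\,dy=1-e^{-t}\sum_{i<N}\frac{t^i}{i!}.
$$
It increases from $0$ to $1$ on $(0,\infty)$. For $t,a>0$ and $|\gamma|<\pi/2$, the two formulae give
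$$
1-\chi(t)\le2^Ne^{-t/2},\qquad\chi(t)\le\frac{e^{at}}{(1+a)^N},\qquad|\chi(te^{i\gamma})|\le\frac{\chi(t)}{(\cos\gamma)^N}. \tag{3.16}
$$
Put $\delta_i:=\delta(z_i)$ and $\chi_i:=\chi(k\delta_i)$. In the last term of (3.12), insert
$$
1=\prod_{i=2}^n\chi_i+\sum_{j=2}^n(1-\chi_j)\prod_{i=j+1}^n\chi_i .
$$
Consider the $j$th term of the sum. Divide $E_j$ at its midpoint, and on each half let $v$ be the nearer vertex. Then
$$
r_j-|z_{j-1}-v|=\int_v^{z_j}\cos\alpha_j\,dz .
$$
By Lemma 3.3, this extends holomorphically in the coordinate $\xi$ of $z_{j-1}$, with imaginary part $O(\langle\xi\rangle\delta_j)$. In a narrow sector, the first bound of (3.16) therefore gives
$$
\big|(1-\chi_j)\,e^{ik(r_j-|z_{j-1}-v|)}\big|\le2^N .
$$
Now integrate over the real variables $z_j,\dots,z_n$. By Proposition 3.5 and (3.11), what remains is an integral with phase $L_{j-1}+|z_{j-1}-v|$ and amplitude $\prec2^Nk^3g_{j-1}$. Corollary 3.8 applies to it.

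*Step 3: the remainder.* It remains to estimate
$$
\mathcal E:=\int_{(n)}e^{ikL_n}A_n\prod_{i=2}^n\chi_i .
$$
If $N\ge2k$, then (3.16) with $a=1$ gives $\chi_i\le(e^{1/2}/2)^N$, and (3.11) completes the proof. So assume $N<2k$, in which case $k^{-M}\lesssim(k+N)^{-M}$.

Fix an itinerary. Cover its indices by the $8M$ blocks $\{i_0,\dots,i_0+\ell\}$, where $i_0=1,1+\ell,\dots,n-\ell$.

Suppose first that in every block the closed edges have no common point. By compactness, $r_{i_0+1}+\dots+r_{i_0+\ell}\gtrsim1$ for each block. Hence $\prod_{i=2}^n(1+kr_i)^{-1/8}\lesssim k^{-M}$. By the remark after (3.11), the itinerary contributes $O(k^{4-M}h^{-2})$.

Otherwise, the closed edges of some block have a common point. Since consecutive edges are distinct, this point is a vertex $v$. Orient the edges of the block away from $v$. The triangle with vertices $v,z_i,z_{i+1}$ has angle $\pi-\beta_i$ at $z_i$, angle $\alpha_{i+1}$ at $z_{i+1}$, and angle at least $\gamma_0$ at $v$. Thus $\beta_i-\alpha_{i+1}\ge\gamma_0$. Summing over the block, and writing $\mathcal J:=\{i_0+1,\dots,i_0+\ell-1\}$, we get
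$$
\sum_{j\in\mathcal J}(\beta_j-\alpha_j)\ge\ell\gamma_0-\pi\ge\pi .
$$
So the derivatives $\sigma_j:=\partial L_n/\partial z_j=\cos\alpha_j-\cos\beta_j$ satisfy
$$
\max_{j\in\mathcal J}\sigma_j\ge2\sin^2\frac\pi{2\ell}. \tag{3.17}
$$

Since $\mathcal J\subset\{2,\dots,n-1\}$, the integrand is holomorphic in the coordinates $\xi_j$ of $z_j$ for $j\in\mathcal J$. Deform the contour by $\xi_j\mapsto\xi_je^{i\varepsilon\sigma_j}$, $j\in\mathcal J$, with $\sigma_j$ evaluated at the real point. Stokes' theorem justifies this: for fixed $k$ and $N$ the integrand has an integrable majorant throughout the sector, so the boundary terms vanish along a sequence of expanding cubes in the variables $\log\xi_j$. By Lemma 3.3 the $\sigma_j$ have bounded derivatives in these variables, so the Jacobian is bounded.

The deformation moves $z_j$ by $i\varepsilon\sigma_j\delta_j+O(\varepsilon^2\sigma_j^2\delta_j)$. The Hessian of $r_j$ is $O(1/r_j)$, and $r_j\gtrsim\delta_{j-1}+\delta_j$. Taylor's theorem therefore gives
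$$
\operatorname{Im}L_n\ge(\varepsilon-C\varepsilon^2)\sum_{j\in\mathcal J}\sigma_j^2\delta_j .
$$
By (3.17), at each point there is a $j\in\mathcal J$ with $\operatorname{Im}L_n\ge2c_2\varepsilon\delta_j$, where $c_2>0$ is independent of the small number $\varepsilon$. The deformed value of each $\delta_j$ has argument $O(\varepsilon)$ and modulus at most $2\delta_j$. So the last two bounds of (3.16) give
$$
\Big|e^{ikL_n}\prod_{i=2}^n\chi_i\Big|\le e^{C\varepsilon^2N}\chi(2k\delta_j)\,e^{-2c_2\varepsilon k\delta_j}\le e^{C\varepsilon^2N}(1+c_2\varepsilon)^{-N}.
$$
For a sufficiently small constant $\varepsilon$, the right-hand side is at most $e^{-c_1N}$. By (3.11), the itinerary contributes $O(k^4h^{-2}e^{-c_1N})$. ∎

## 4. $hp$ approximation space

Theorem 3.9 calls for a mesh graded geometrically towards the edges and towards the lines $\mathcal L_n(F)$.

**Definition 4.1.** The lines $\mathcal L_n(F)$ cut each face $F$ into convex polygons. Triangulate each polygon using its own vertices. For each triangle, and each of the six orderings of its vertices, the *elements* are the images under (3.2) of the rectangles
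$$
(2^{-i},2^{1-i})\times(2^{-j},2^{1-j}),\qquad1\le i,j\le p .
$$
The space $V_{n,p}\subset L^2(\Gamma)$ is spanned by the functions that equal
$$
\xi^a\eta^be^{ik\psi},\qquad a,b\in\{0,\dots,p\},\quad\psi\in\mathcal P_n(F),
$$
on one element of a face $F$ and vanish elsewhere.

The elements are disjoint. Apart from element boundaries, any point not covered by them has a barycentric coordinate of at most $2^{-p}$ in its triangle. The uncovered set thus has area $O(2^{-p})$.

**Theorem 4.2.** *For every convex polyhedron $\Omega$ and every $M\in\mathbb N$, there exist $n\in\mathbb N$ and $C,\tau>0$, depending only on $\Omega$ and $M$, with the following property. For all $k\ge1$, all incident directions $d$ and all $p\in\mathbb N$, we have $\dim V_{n,p}\le Cp^4$ and*
$$
\inf_{w\in V_{n,p}}\|\phi-w\|_{L^2(\Gamma)}\le Ck\left(e^{-\tau p}+(k+p)^{-M}\right). \tag{4.1}
$$

*Proof.* Put $\kappa:=\frac14(\frac12-\frac1{q_0})$, with $q_0$ from Lemma 2.1. Choose an integer $M'\ge(M+3)/\kappa$ and let $n:=1+8M'\ell$. The numbers of triangles and phases are bounded independently of $k$ and $d$, which gives the dimension bound. We apply Theorem 3.9 with $M'$ in place of $M$.

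Fix an ellipse with foci $1$ and $2$ that lies in $\Sigma_\varepsilon\cap\{1/2<|w|<3\}$. For each element, the amplitudes $V_\psi$ are holomorphic on the product of two dilated copies of this ellipse. Over the corresponding range of $(|\xi|,|\eta|)$, each barycentric coordinate varies by a bounded factor. So does $h$, since it is a minimum of positive affine functions.

Truncating the tensor-product Chebyshev series of $V_\psi$ at degree $p$ therefore gives a pointwise error $\lesssim2^Nk^4h^{-2}e^{-c_3p}$, for a constant $c_3>0$. Take $N:=\lceil c_3p/2\rceil$. We obtain $w\in V_{n,p}$ and a constant $c_4\in(0,1]$ such that, on every element,
$$
|\phi-w|\lesssim k^4h^{-2}\varrho,\qquad\varrho:=e^{-c_4p}+(k+p)^{-M'}.
$$
Keep $w$ on the elements that contain a point with $h\ge\varrho^{1/4}$. The error there is $\lesssim k^4\varrho^{1/2}$. Set $w=0$ on the rest of $\Gamma$, which has area $\lesssim\varrho^{1/4}$. By Hölder's inequality and Lemma 2.1, the $L^2$ norm of $\phi$ on that set is $\lesssim k^3\varrho^\kappa$. Hence
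$$
k^{-1}\|\phi-w\|_{L^2(\Gamma)}\lesssim k^3\varrho^\kappa\lesssim k^3e^{-c_4\kappa p}+(k+p)^{-M}.
$$
This proves (4.1) when $k^3\le e^{c_4\kappa p/2}$.

For larger $k$ we use the physical optics approximation
$$
\Psi:=ik\,(d\cdot\mathbf n-|d\cdot\mathbf n|)\,u^i .
$$
Its restriction to the union of the elements belongs to $V_{n,p}$. By Lemma A.1, the error of this restriction is $\lesssim k(k^{-1/14}+2^{-p/2})$. Since now $k^{-1/14}\le e^{-c_4\kappa p/84}$, (4.1) holds in this case too. ∎

**Remark 4.3.** We have $\|\phi\|_{L^2(\Gamma)}\gtrsim k$. For large $k$ this follows from Lemma A.1 and $\|\Psi\|_{L^2(\Gamma)}\gtrsim k$. For bounded $k$ it follows from $\mathcal S_k\phi=u^i$. So (4.1) gives (1.1). In particular, a relative error $\mathrm{tol}\in(0,1)$ is attained with $O(\mathrm{tol}^{-4/M})$ DOFs, for every frequency and every incident direction.

## 5. Galerkin method

The Galerkin approximation $\phi_p\in V_{n,p}$ is defined by
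$$
(\mathcal A_k\phi_p,w)_{L^2(\Gamma)}=(f_k,w)_{L^2(\Gamma)}\qquad\text{for all }w\in V_{n,p}. \tag{5.1}
$$

**Theorem 5.1.** *Problem (5.1) has a unique solution for all $k\ge1$, $d$, $n$ and $p$. For every $M\in\mathbb N$ there exist $n$, $C$ and $\tau>0$, depending only on $\Omega$ and $M$, such that*
$$
\|\phi-\phi_p\|_{L^2(\Gamma)}\le C\left(k^2e^{-\tau p}+(k+p)^{-M}\right). \tag{5.2}
$$
*In particular, for $k\ge2$ the choice $p=\lceil(M+2)\tau^{-1}\log k\rceil$ gives an error $O(k^{-M})$ with $O(\log^4k)$ DOFs.*

*Proof.* By (2.2), the Lax–Milgram theorem and Céa's lemma, the solution exists, is unique, and is quasi-optimal with a constant $O(k)$. Apply Theorem 4.2 with $M+2$ in place of $M$. ∎

The far-field pattern is $u^\infty(\hat x):=-(4\pi)^{-1}\int_\Gamma e^{-ik\hat x\cdot y}\phi(y)\,ds(y)$. Define $u_p^\infty$ and $u_p^s$ by replacing $\phi$ with $\phi_p$ here and in (2.1).

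**Corollary 5.2.** *The error $\|u^\infty-u_p^\infty\|_{L^\infty(S^2)}$ satisfies the bound in (5.2). So does $\operatorname{dist}(x,\Gamma)\,|u^s(x)-u_p^s(x)|$, uniformly for $x\in D$.*

*Proof.* Apply the Cauchy–Schwarz inequality to the two integral representations. ∎

## 6. Conclusions and further work

For every sound-soft convex polyhedron, the Neumann trace can be approximated to a given relative accuracy from an explicit space whose dimension is bounded independently of the frequency and the incident direction. The Galerkin method on this space is stable for every choice of parameters, and $O(\log^4k)$ DOFs suffice for it at high frequencies.

These results concern the number of DOFs. We have not analysed the cost of evaluating the oscillatory Galerkin integrals or the conditioning of the spanning set, and we have not implemented the method. The constants grow with $M$, and our bound on the number of phases is exponential in $n$. Definition 3.6 also includes phases and lines that are convenient for the proof but are not predicted by the geometrical theory of diffraction. A practical method should use a much smaller set.

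A natural next step is to couple this space to standard spaces on small neighbouring obstacles, as Gibbs et al. (2021) do in two dimensions. This would need a version of Step 1 in the proof of Theorem 3.9 for point-source incidence. Non-convex polyhedra need a further idea, because the wedges of Lemma 3.4 then no longer lie in $D$.

## References

Asheim, A. & Svensson, U. P. (2013) An integral equation formulation for the diffraction from convex plates and polyhedra. *J. Acoust. Soc. Am.*, 133, 3681–3691.

Bonnet-Ben Dhia, A.-S., Chandler-Wilde, S. N. & Fliss, S. (2022) On the half-space matching method for real wavenumber. *SIAM J. Appl. Math.*, 82. arXiv:2111.06793.

Bowman, J. J., Senior, T. B. A. & Uslenghi, P. L. E. (eds) (1969) *Electromagnetic and Acoustic Scattering by Simple Shapes*. North-Holland.

Chandler-Wilde, S. N., Graham, I. G., Langdon, S. & Spence, E. A. (2012) Numerical-asymptotic boundary integral methods in high-frequency acoustic scattering. *Acta Numer.*, 21, 89–305.

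Chandler-Wilde, S. N., Hewett, D. P., Langdon, S. & Twigger, A. (2015) A high frequency boundary element method for scattering by a class of nonconvex obstacles. *Numer. Math.*, 129, 647–689.

Chandler-Wilde, S. N. & Langdon, S. (2007) A Galerkin boundary element method for high frequency scattering by convex polygons. *SIAM J. Numer. Anal.*, 45, 610–640.

Chandler-Wilde, S. N., Moiola, A., Spence, E. A. & Smyshlyaev, V. P. (2016) High frequency: open problem session. Slides, *Mathematical and Computational Aspects of Maxwell's Equations*, Durham.

Chaumont-Frelet, T., Ingremeau, M. & Proust, F. (2026) An efficient Galerkin method for high-frequency scattering problems using Wilson bases. arXiv:2607.19950.

Dauge, M. (1988) *Elliptic Boundary Value Problems on Corner Domains*. Lecture Notes in Mathematics 1341. Springer.

Ganesh, M. & Hawkins, S. C. (2011) A fully discrete Galerkin method for high frequency exterior acoustic scattering in three dimensions. *J. Comput. Phys.*, 230, 104–125.

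Gibbs, A., Chandler-Wilde, S. N., Langdon, S. & Moiola, A. (2021) A high frequency boundary element method for scattering by a class of multiple obstacles. *IMA J. Numer. Anal.*, 41. arXiv:1903.04449.

Grisvard, P. (1992) *Singularities in Boundary Value Problems*. Masson and Springer.

Hannay, J. H. & Thain, A. (2003) Exact scattering theory for any straight reflectors in two dimensions. *J. Phys. A*, 36. arXiv:physics/0303093.

Hargreaves, J. A., Lam, Y. W., Langdon, S. & Hewett, D. P. (2015) A high-frequency BEM for 3D acoustic scattering. *Proc. ICSV22*, Florence.

Hewett, D. P., Langdon, S. & Chandler-Wilde, S. N. (2015) A frequency-independent boundary element method for scattering by two-dimensional screens and apertures. *IMA J. Numer. Anal.*, 35, 1698–1728.

Hewett, D. P., Langdon, S. & Melenk, J. M. (2013) A high frequency $hp$ boundary element method for scattering by convex polygons. *SIAM J. Numer. Anal.*, 51, 629–653.

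Huybrechs, D. & Vandewalle, S. (2006) On the evaluation of highly oscillatory integrals by analytic continuation. *SIAM J. Numer. Anal.*, 44, 1026–1048.

Keller, J. B. (1962) Geometrical theory of diffraction. *J. Opt. Soc. Am.*, 52, 116–130.

Macdonald, H. M. (1915) A class of diffraction problems. *Proc. London Math. Soc.* (2), 14, 410–427.

Morawetz, C. S. & Ludwig, D. (1968) An inequality for the reduced wave operator and the justification of geometrical optics. *Comm. Pure Appl. Math.*, 21, 187–203.

Rubinowicz, A. (1917) Die Beugungswelle in der Kirchhoffschen Theorie der Beugungserscheinungen. *Ann. Phys.*, 53, 257–278.

Spence, E. A., Chandler-Wilde, S. N., Graham, I. G. & Smyshlyaev, V. P. (2011) A new frequency-uniform coercive boundary integral equation for acoustic scattering. *Comm. Pure Appl. Math.*, 64, 1384–1415.

## Appendix A. An error bound for physical optics

The argument follows the method of Morawetz & Ludwig (1968). Any exponent less than one would serve our purpose, and we make no attempt to optimise it.

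**Lemma A.1.** *Uniformly in $k\ge1$ and $d$, we have $\|\phi-\Psi\|_{L^2(\Gamma)}\lesssim k^{13/14}$.*

*Proof. Step 1: an a priori estimate.* Let $w$ be radiating, smooth in $D$, and in $H^{s_0}$ near $\Gamma$ for some $s_0>3/2$. Suppose that $f:=(\Delta+k^2)w$ is supported in a fixed ball. We claim that
$$
\|\partial_{\mathbf n}w\|_{L^2(\Gamma)}\lesssim\|\nabla_\Gamma w\|_{L^2(\Gamma)}+k\|w\|_{L^2(\Gamma)}+\|f\|_{L^2(D)}. \tag{A.1}
$$
Put $\tilde w:=e^{-ik|x|}w$ and $Zw:=e^{ik|x|}(x\cdot\nabla\tilde w+\tilde w)$. The Morawetz–Ludwig identity is
$$
2\operatorname{Re}(\overline{Zw}\,f)=\nabla\cdot\Big[2\operatorname{Re}(\overline{Zw}\,\nabla w)+(k^2|w|^2-|\nabla w|^2)\,x\Big]-|\nabla\tilde w|^2 .
$$
Integrate it over the exterior of $t\Omega$ and let $t\downarrow1$. The flux at infinity vanishes by the radiation condition. On $\Gamma$, the normal component of the bracket is $(x\cdot\mathbf n)|\partial_{\mathbf n}w|^2$, plus terms that are $O(Y|\partial_{\mathbf n}w|+Y^2)$ with $Y:=|\nabla_\Gamma w|+k|w|$.

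Hardy's inequality along rays from the origin gives $\|Zw/|x|\|_{L^2(D)}\le3\|\nabla\tilde w\|_{L^2(D)}$. Since $x\cdot\mathbf n\gtrsim1$, Young's inequality now gives (A.1).

*Step 2: an approximate solution.* Put $\varrho:=k^{-1/7}$, and fix $\zeta\in C_c^\infty(\mathbb R)$ with $\zeta=1$ on $[-2,2]$. For each face $F$ choose $\chi_F\in C_c^\infty(F)$, equal to one where $h\ge\varrho$, whose derivatives of order $j\ge0$ are $O(\varrho^{-j})$.

Take coordinates $(x',x_3)$ with $F\subset\{x_3=0\}$ and $\Omega\subset\{x_3<0\}$. Let $e_F$ be the plane wave with direction $d^+:=(d',|d_3|)$ that equals $u^i$ on $F$. For $x_3\ge0$ define an amplitude $a_F$ by
$$
\begin{aligned}
a_F(y+td^+)&:=\chi_F(y)\,\zeta(t)\quad(y_3=0,\ t\ge0)&&\text{if }|d_3|\ge\varrho^2,\\
a_F(x',x_3)&:=\chi_F(x')\,\zeta(x_3/\varrho^2)&&\text{if }|d_3|<\varrho^2.
\end{aligned}
$$
Extend $v_F:=a_Fe_F$ by zero to the rest of $D$. It is smooth on $\overline D$ and vanishes near the other faces. We have
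$$
(\Delta+k^2)v_F=(\Delta a_F+2ik\,d^+\!\cdot\nabla a_F)\,e_F,\qquad|\Delta a_F|\lesssim\varrho^{-6}.
$$

If $|d_3|<\varrho^2$, then $\|d^+\cdot\nabla a_F\|_{L^2(D)}\lesssim\varrho^{1/2}$, and we put $w_F:=0$.

If $|d_3|\ge\varrho^2$, let $w_F$ be the convolution of $\Phi(|\cdot|)$ with $2ik\chi_F(y)\zeta'(t)e_F$. Then $(\Delta+k^2)(v_F+w_F)=e_F\Delta a_F$. For $x\in\Gamma$, $y\in F$ and $t\ge2$, the phase $t+|y+td^+-x|$ has $t$-derivative at least one. Repeated integration by parts in $t$, which does not differentiate $\chi_F$, gives $|w_F|+|\nabla w_F|\lesssim k^{-1}$ on $\Gamma$.

Apply (A.1) to $w:=u^s+\sum_F(v_F+w_F)$. On each face $F$ we have $u^s+v_F=-(1-\chi_F)u^i$. The right-hand side of (A.1) is therefore $\lesssim k\varrho^{1/2}+\varrho^{-6}\lesssim k^{13/14}$.

Finally, $\partial_{\mathbf n}v_F=ik|d_3|\chi_Fu^i+O(\varrho^{-3})$ on $F$. Hence $\partial_{\mathbf n}u^s=-ik|d\cdot\mathbf n|\,u^i+O(k^{13/14})$ in $L^2(\Gamma)$, which proves the lemma. ∎
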